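\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\FI}{\mathbf{FI}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}

\title{Noetherianity beyond Gr\"obner categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sam and Snowden proved that finitely generated representations of a quasi-Gr\"obner category are noetherian, and asked for an extension to categories built from matchings. In characteristic $0$, we extend their theorem to categories whose morphisms carry decorated blocks of size at most three. The main point is that a twisted commutative algebra finitely generated in degrees $\le 3$ over a noetherian $\bQ$-algebra is noetherian. This covers the coordinate rings of tuples of matrices, of cubic forms, and of $3$-tensors. In every positive characteristic, we construct a finitely generated twisted commutative algebra that is not noetherian.
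\end{abstract}

\maketitle

\section{Introduction}

A {\bf block structure} is a functor $\cB$ from non-empty finite sets and bijections to finite sets, which is empty on all large sets. It defines a category $\FI[\cB]$. The objects are finite sets, and a morphism is an injection together with a partition of the complement of its image into blocks, each block $T$ being decorated by an element of $\cB(T)$. Three examples are:
\begin{itemize}
\item Blocks of size one with $d$ colors. This is the category $\FI_d$.
\item Undecorated blocks of size two. This is the category of matchings, whose complex representations are equivariant modules over $\Sym(\Sym^2\mathbf{C}^\infty)$.
\item Undecorated blocks of size three. Here one gets equivariant modules over $\Sym(\Sym^3\mathbf{C}^\infty)$, the coordinate ring of the space of cubic forms.
\end{itemize}
In general, $\Rep_\bk(\FI[\cB])$ is the category of modules over the free twisted commutative algebra (tca) on $\cB$. We call it, or the tca, {\bf noetherian} if submodules of finitely generated modules are finitely generated.

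The main theorem of Sam and Snowden \cite[Theorem 1.1.3]{SS} states that $\Rep_\bk(\cC)$ is noetherian when $\bk$ is left-noetherian and there is an essentially surjective functor $\cG\to\cC$ with property~(F) from a Gr\"obner category $\cG$. It handles blocks of size one. Matchings are posed as an open problem in \cite[\S 11.4]{SS}, since their ordered version has infinite anti-chains. The statement one would like is that every finitely generated tca over a noetherian ring is noetherian. We prove this through degree three in characteristic $0$, and show that it is false in every positive characteristic.

\subsection{Noetherianity}

\begin{theorem}\label{thm:cat}
Let $\cG$ be a Gr\"obner category and $\cB$ a block structure whose blocks have size at most $3$. Suppose that $\cG\times\FI[\cB]\to\cC$ is essentially surjective and has property~{\rm (F)}. Then $\Rep_\bk(\cC)$ is noetherian for every commutative noetherian $\bQ$-algebra $\bk$.
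\end{theorem}

For these rings the theorem contains that of Sam and Snowden, by projecting $\cG\times\FI$ to $\cG$. It is a consequence of the following result.

\begin{theorem}\label{thm:tca}
Let $\bk$ be a commutative noetherian $\bQ$-algebra. A tca generated over $\bk$ by finitely many elements of degree at most $3$ is noetherian. The same holds for twisted supercommutative algebras.
\end{theorem}

The proof also bounds syzygies (Theorem~\ref{thm:tame}). For example, given a $\mathbf{GL}$-stable ideal of $\Sym(\Sym^3\mathbf{C}^\infty)$, there is a constant $C$ such that the $i$th syzygies of its specialization to $\mathbf{C}^n$ are generated in degrees $\le C(i+1)$, for all $i$ and $n$.

\subsection{Positive characteristic}

Let $\mathcal{L}_d$ be the block structure of linear orders on $d$-element sets. Its tca is free on one generator of degree $d$.

\begin{theorem}\label{thm:p}
Let $\bk$ be a ring in which the prime $p$ is not invertible, and let $q\ge3$ be a power of $p$. Then $\Rep_\bk(\FI[\mathcal{L}_d])$ is not noetherian for any $d\ge 2q$.
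\end{theorem}

In particular, for $d\ge 6$ the category $\FI[\mathcal{L}_d]$ satisfies no noetherianity criterion that works over all fields. We do not settle degrees $\ge4$ in characteristic $0$, or the category of matchings in positive characteristic.

\subsection{The method}

We prove that all finitely generated modules have finite, linearly bounded Koszul homology. This property admits noetherian induction on arbitrary ideals, so we may work over a prime algebra whose torsion modules already have it. If the generators of top degree satisfy no relation, we study modules by differentiating them. If they satisfy a relation, then some combination of them vanishes on a subspace of finite codimension. We then pass to a Grassmannian, over which the algebra has fewer generators of top degree. Returning from the Grassmannian costs $O(\sqrt n)$ cohomological degrees in degree $n$, and the linear bound absorbs this loss.

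\subsection{Relation to previous work}

\begin{itemize}
\item In characteristic $0$, noetherianity was known for bounded tca's, including those generated in degree one \cite{Sn1,NSS1}. It was also known for a short list of algebras generated in degree two, such as the symmetric and exterior algebras on $\Sym^2$ and $\bigwedge^2$ \cite{NSS1,NSS2}. See \cite{CDS,DL} for recent accounts. To our knowledge, Theorem~\ref{thm:tca} is new already for two symmetric matrices.
\item Topological noetherianity was proved for cubics in \cite{DES} and in all degrees by Draisma \cite{Dr}. We borrow the role of linear slices from the first paper, and the differentiation of a minimal equation from the second. The use of super vector spaces to detect primes, and Lemma~\ref{lem:null}, are due to Snowden \cite{Sn2}.
\item The idea of combining finiteness of $\Tor$ for torsion modules with a study of modules modulo torsion comes from \cite{NSS1}. Our functor $\delta$ generalizes the derivative of $\FI$-modules \cite{CEFN}. Section~\ref{s:coh} is an algebraic form of the Kempf--Lascoux--Weyman method \cite{We}, and depends on a theorem of Raicu and Weyman \cite{RW}. Super Grassmannians were related to determinantal syzygies in \cite{SS2}.
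\item Ai and Shi \cite{AS} recently gave a variant of the Sam--Snowden criterion that needs no ordering, for categories with a faithful functor to $\FI$. The forgetful functor on matchings is not faithful. See \cite{La,Kh} for further work on orderings in degree two.
\item Ganapathy \cite{G1,G2} found non-noetherian algebras in strict polynomial functors in positive characteristic. Those examples rely on Frobenius twists, which vanish on passing to tca's, and \cite[\S 3.5]{G2} records the problem for tca's as open in all characteristics. Like \cite{G2}, our example uses modular invariant theory. It was suggested by negligible morphisms in the Temperley--Lieb category.
\end{itemize}

\subsection{Guide to the paper}

Sections \ref{s:generic} and \ref{s:der} study prime algebras, and \S\ref{s:tame} sets up the induction. Its two cases occupy \S\ref{s:free} and \S\S\ref{s:coh}--\ref{s:proof}. Theorem~\ref{thm:p} is proved in \S\ref{s:p}, which can be read on its own.

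\subsection{Notation}

In \S\S\ref{s:generic}--\ref{s:proof}, an {\bf object} is a functor $S\mapsto M[S]$ from finite sets and bijections to $\bQ$-vector spaces graded by a {\bf parity} in $\mathbf{Z}/2$ and a {\bf weight} in $\mathbf{Z}$. Elements of $M[S]$ have {\bf labels} $S$ and {\bf degree} $\#S$. We put $(M\otimes N)[S]=\bigoplus_{S=S_1\amalg S_2}M[S_1]\otimes N[S_2]$. Algebras are commutative for the sign rule given by parity, and we omit the signs dictated by that rule. Subobjects are graded.

For a super vector space $U$, put $M(U)=\bigoplus_n(M[n]\otimes U^{\otimes n})_{S_n}$. This is an exact tensor functor of $M$. Let $V$ be the object with $V(U)=U$. Put $\partial M[S]=M[S\amalg\{*\}]$. For $m\in\partial M(U)$ and $u\in U$, substituting $u$ for $*$ gives $m(u)\in M(U)$.

Let $W=\bQ^{\infty|\infty}$, with its standard basis, and let $\fg=\mathfrak{gl}(W)\times\bQ$, where the second factor acts on $M(W)$ by the weight. We use these standard facts \cite{BR,DEP}.
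\begin{enumerate}
\item[(S1)] Subobjects of $M$ correspond to $\fg$-stable super subspaces of $M(W)$.
\item[(S2)] Let $M$ be a module over an algebra $R$. If $g\in R(U)$ and a homogeneous $m\in M(U')$ satisfy $gm=0$ in $M(U\oplus U')$, then the ideal generated by $g$ kills the submodule generated by $m$.
\item[(S3)] $\mathbf{S}_\lambda(\bQ^{a|b})=0$ if and only if $\lambda_{a+1}>b$.
\item[(S4)] In $\Sym(U\otimes Y)=\bigoplus_\lambda\mathbf{S}_\lambda U\otimes\mathbf{S}_\lambda Y$, the summand $\mu$ generates the ideal formed by the summands $\lambda\supseteq\mu$.
\end{enumerate}

\section{Prime algebras}\label{s:generic}

Here we attach a local ring to a prime algebra. Throughout, $R$ is {\bf prime}: it is non-zero, and products of non-zero ideals are non-zero. An $R$-module is {\bf torsion} if it is a sum of submodules, each killed by a non-zero ideal. An {\bf isogeny} is a map with torsion kernel and cokernel.

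\subsection{The generic point}

\begin{lemma}[Snowden]\label{lem:null}
If $J\subset R$ is a non-zero ideal, then $J(W)$ contains an even non-nilpotent element.
\end{lemma}

\begin{proof}
Suppose not, and take a non-zero homogeneous $g\in J[n]$. It defines a natural map $\Sym(\bQ g\otimes U_1\otimes\cdots\otimes U_n)\to R(U_1\oplus\cdots\oplus U_n)$. We claim that for each $j$ there is $N$ such that this map kills $\Sym^N$ whenever $U_1,\dots,U_j$ are lines. This holds for $j=n$ by assumption.

Assume it for $j\ge1$. Fix lines $U_1,\dots,U_{j-1}$ and let $Y$ be the product of all factors but $U_j$. The kernel is an ideal of $\Sym(U_j\otimes Y)$, natural in $U_j$. Taking $U_j$ to be an even or odd line shows that it contains the summands $(N)$ and $(1^N)$. By (S4) it contains $\Sym^{N^2}$, which gives the claim for $j-1$. The case $j=0$ says that $g$ generates a nilpotent ideal, a contradiction.
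\end{proof}

\begin{proposition}\label{prop:O}
The even non-nilpotent elements of $R(W)$ are non-zerodivisors. Let $\cO$ be the local ring obtained by inverting them, and put $M_\cO=\cO\otimes_{R(W)}M(W)$.
\begin{enumerate}
\item[(a)] $M$ is torsion if and only if $M_\cO=0$.
\item[(b)] Every proper $\fg$-stable ideal of $\cO$ is zero.
\item[(c)] If $M_\cO$ is finitely generated then it is free, and $N_\cO$ is a summand of it for each submodule $N\subset M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g$ be even and non-nilpotent. If $gm=0$ then $g^2Xm=0$ for $X\in\fg$. So the elements of $M(W)$ killed by powers of $g$ form $M'(W)$ for a submodule $M'$. Evaluating elements of $M'[S]$ on distinct basis vectors not occurring in $g$, and using (S2), we see that $M'$ is torsion. For $M=R$ this forces $M'=0$. This gives the first assertion, and (a) and (b) follow with Lemma~\ref{lem:null}.

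For (c), choose a minimal homogeneous generating set. The coefficients of the relations generate a proper ideal. Applying $\fg$ to a relation shows that this ideal is stable, so it is zero. The last statement follows since $(M/N)_\cO$ is free.
\end{proof}

Thus the torsion modules form a localizing subcategory. We write $\kappa$ for the residue field of $\cO$.

\subsection{Constants}\label{ss:const}

By (b), the ring $F=\cO^\fg$ is a purely even field. By (S1), the subring $F\cdot R(W)$ of $\cO$ is $R_F(W)$ for a quotient $R_F$ of $F\otimes R$. The algebra $R_F$ is prime and has the same local ring $\cO$, so $R\to R_F$ is an isogeny.

Let $H$ be a finite-dimensional super vector space of a single weight, and let $E\subset R\otimes H$ be a submodule. Then
\begin{equation}\label{eq:const}
E_\cO=\cO\otimes_FH'\quad\text{for a unique subspace } H'\subset F\otimes H.
\end{equation}
Indeed, $E_\cO$ is a summand, so it has a basis in reduced echelon form. As it is $\fg$-stable, the entries of this basis are killed by $\fg$.

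\section{Derivatives}\label{s:der}

The aim of this section is to turn a relation among forms of degree at most three into a subspace on which one of them vanishes. We keep a prime algebra $R$.

\subsection{Linear forms}

Elements $a\in(\partial R)_\cO$ are linear forms on $W_\cO=\cO\otimes W$, compatibly with $\fg$. A form that vanishes on $W$ is zero, as one sees by evaluating on a basis vector not occurring in it. Write $\bar a\colon W\to\kappa$ for the reduction of $a$.

Let $\cF\subset\partial R$ be a submodule, and let $\cF^\perp\subset W_\cO$ be the common kernel of $\cF_\cO$. We say $\cF$ has {\bf finite rank} if the reductions of its forms span a finite-dimensional $\kappa$-space. We say it is {\bf separated} if $\cF_\cO$ is spanned by even and odd forms with linearly independent reductions.

\begin{lemma}\label{lem:dual}
If $\cF$ has finite rank, there are $a_1,\dots,a_e\in\cF_\cO$ and $u_1,\dots,u_e\in W$ such that $(a_i(u_j))$ is the identity matrix and $a=\sum_j a(u_j)a_j$ for all $a\in\cF_\cO$. In particular, $\cF$ is separated.
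\end{lemma}

\begin{proof}
Choose homogeneous $a_i$ whose reductions form a basis of the span, and basis vectors $u_j$ with $(a_i(u_j))$ invertible. Normalize the $a_i$ to make this matrix the identity. Let $\cF'\subset\cF_\cO$ be the annihilator of the $u_j$, and $W'\subset W_\cO$ that of the $a_i$. The ideal
\[
\mathfrak{a}=\langle\cF',W'\rangle=\langle\cF',W_\cO\rangle=\langle\cF_\cO,W'\rangle
\]
is proper, since forms in $\cF'$ reduce to zero. The displayed equalities and the Leibniz rule show that it is $\fg$-stable. So $\mathfrak{a}=0$, and $\cF'=0$.
\end{proof}

Put $\delta_\cF M=\coker(\cF\otimes_RM\to\partial M)$. This functor is right exact and preserves torsion modules.

\begin{lemma}\label{lem:exact}
If $\cF$ is separated, then $\cF\otimes_RM\to\partial M$ has torsion kernel for all $M$, and $\delta_\cF$ is exact modulo torsion.
\end{lemma}

\begin{proof}
Suppose $\sum a_im_i=0$ in $(\partial M)_\cO$, with the $\bar a_i$ independent. Evaluating on vectors $u_j$ with $(a_i(u_j))$ invertible gives $m_i=0$. The second claim follows from the snake lemma.
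\end{proof}

\subsection{The functor $\delta$}

Put $\delta=\delta_{\partial R}$. We have $\delta(R\otimes U)=R\otimes\partial U$ for any object $U$, and $\delta(M\otimes V)=(\delta M\otimes V)\oplus M$. So if $M$ is finitely generated, then so is each $\delta^jM$, and $\delta^jM=0$ for $j\gg0$.

A map of objects $M\to N\otimes V$ is the same as a map $\partial M\to N$. The first is $R$-linear exactly when the second is $R$-linear and kills $\partial R\cdot M$. Thus $\delta$ is left adjoint to $-\otimes V$. The unit $\eta\colon M\to\delta M\otimes V$ sends $m\in M[S]$ to $\sum_{s\in S}m_s\otimes s$, where $m_s$ is the class of $m$ with $s$ renamed $*$.

\begin{lemma}\label{lem:small}
Let $Y$ be a finitely generated $R$-module.
\begin{enumerate}
\item[(a)] If $\delta Y$ is torsion, then $Y_\cO$ is finitely generated.
\item[(b)] If $\delta^2Y$ is torsion, then $(\ker\eta)_\cO$ lies in a finitely generated submodule of $Y_\cO$.
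\end{enumerate}
\end{lemma}

\begin{proof}
Fix finitely many generators $y_\alpha\in Y[S_\alpha]$, and suppose that a non-zero ideal $J$ kills $\delta^{j+1}Y$. By Lemma~\ref{lem:null}, some $h\in J[T]$ takes a unit value on a tuple $t$ of basis vectors. Given $j+1$ labels of $y_\alpha$, we can write $hy_\alpha$ as a sum of products $ry_\beta$ in which $r$ carries at least one of those labels. Now evaluate $h$ at $t$, and $y_\alpha$ at basis vectors, of which more than $j$ (with multiplicity) lie outside $t$. This expresses the value of $y_\alpha$ through values of generators with fewer arguments outside $t$. So $Y_\cO$ is spanned by the values with at most $j$ such arguments. For $j=0$, this is (a).

Let $j=1$. Then $Y_\cO$ is spanned by finitely many elements together with the $y(w)$, where $w\in W$ and $y$ runs over a finite subset of $\partial Y(W)$. By (a), $(\delta Y)_\cO$ is free of finite rank. Choose $z_1,\dots,z_n\in\partial Y(W)$ whose classes $[z_l]$ form a basis. Each $y$ is a combination of the $z_l$ and finitely many elements of $(\partial R)_\cO\cdot Y_\cO$. Hence
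\[
Y_\cO=Y_0+\textstyle\sum_l z_l(W_\cO)
\]
with $Y_0$ finitely generated. Take a finite-dimensional $U\subset W$ with $z_l\in\partial Y(U)$ and $\eta(Y_0)\subset(\delta Y)_\cO\otimes U$. Modulo $(\delta Y)_\cO\otimes U$ we have $\eta(z_l(w))=[z_l]\otimes w$. So if $\eta$ kills $y_0+\sum z_l(w_l)$, every $w_l$ lies in $\cO\otimes U$. This proves (b).
\end{proof}

\subsection{Slices}\label{ss:slice}

From now on, $\bk$ is a commutative noetherian $\bQ$-algebra and
\[
A=\bk\otimes\Sym(G),\qquad G=G_0\oplus\cdots\oplus G_d,\qquad d\le3,
\]
where $G_i$ has finite length, degree $i$ and weight $1$. Suppose $d\ge1$. Let $R$ be a prime quotient of $A$, and let $D\subset R$ be the image of $\bk\otimes\Sym(G_{<d})$. We call $R$ {\bf relatively free} if $D\otimes\Sym(G_d)\to R$ is an isomorphism. Put $H=G_d[d]$. Elements of $F\otimes H$ give $d$-linear forms on $W_\cO$.

\begin{proposition}\label{prop:slice}
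If $R$ is not relatively free, there are a submodule $\cF\subset\partial R$ of finite rank and a non-zero homogeneous $\varphi\in F\otimes H$ whose restriction to $\cF^\perp$ is zero.
\end{proposition}

\begin{proof}
Let $N$ be the kernel of $R\otimes\partial G\to\partial R$. Take a non-zero multilinear element of least degree in the kernel of $D\otimes\Sym(G_d)\to R$. In some non-zero component, one of its labels lies in a factor $G_d$. Renaming this label $*$ gives an element of $N$. By minimality, its projection to $R\otimes\partial G_d$ is non-zero. This property of $N$ passes to $R_F$, and the conclusion for $R_F$ gives it for $R$ by intersecting with $\partial R$. So assume $R=R_F$.

We have $\partial G_d=(H\otimes V^{\otimes(d-1)})^{S_{d-1}}$. Let $E\subset R\otimes H$ be the image of $\delta^{d-1}N$. It is the smallest submodule such that $N$ projects into $E\otimes V^{\otimes(d-1)}$, so it is non-zero. With $H'$ as in \eqref{eq:const},
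\[
N\subset L=\big(R\otimes_F(H'\otimes V^{\otimes(d-1)})^{S_{d-1}}\big)\oplus(R\otimes\partial G_{<d}).
\]
The submodule $Y=L/N$ of $\partial R$ is finitely generated, and $\delta^{d-1}Y=(R\otimes_FH')/E$ is torsion. Take a non-zero homogeneous $\varphi\in H'$. Then $\varphi(*,w_2,\dots,w_d)\in Y(W)$ for $w_i\in W$.

If $d=1$ then $Y_\cO=0$, and we take $\cF=0$. If $d=2$ we take $\cF=Y$, by Lemma~\ref{lem:small}(a). Let $d=3$. Then
\[
\eta(\varphi(*,v,w))=\alpha(v)\otimes w+\beta(w)\otimes v
\]
for certain $\alpha,\beta\in(\delta Y)[1]$. Put $Z=(\delta Y)^{\oplus2}$ and consider $\gamma=(\alpha,\beta)\colon W_\cO\to Z_\cO$. As $\delta Z$ is torsion, $Z_\cO$ has a finite basis $e_l$, and $\gamma=\sum a_le_l$ with $a_l\in(\partial R)_\cO$.

Let $\cF_1\subset\partial R$ be the submodule of forms vanishing on $\ker\gamma$. It has finite rank, because the image of $\gamma$ is finitely generated by Proposition~\ref{prop:O}(c). The $a_l$ lie in $(\cF_1)_\cO$, so $\cF_1^\perp=\ker\gamma$. Let $\cF_2\subset Y$ be the kernel of $\eta$, which has finite rank by Lemma~\ref{lem:small}(b). For $v,w\in\cF_1^\perp$ we have $\varphi(*,v,w)\in(\cF_2)_\cO$. So $\cF=\cF_1+\cF_2$ works.
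\end{proof}

\begin{corollary}\label{cor:sep}
If $R$ is relatively free, then $\partial R$ is separated.
\end{corollary}

\begin{proof}
Decompose $G_2$ into irreducibles, and let $P$ be a maximal sum of these such that $\Sym(P)\to R$ is injective. Put $P^+=P\oplus G_3$, where $G_i=0$ for $i>d$. Then $\Sym(P^+)\to R$ is injective, so a basis of the even part of $P^+(W)$ is algebraically independent in $\kappa$.

We claim that $\rho\colon\kappa\otimes\partial P^+(W)\to\Hom(W,\kappa)$ is injective. Given finitely many linearly independent homogeneous $b_i\in\partial P^+(W)$, choose distinct new basis vectors $w_i$ of the same parities. The matrix $(\bar b_i(w_j))$ has two diagonal blocks with algebraically independent entries, and vanishes elsewhere. It is therefore invertible, proving the claim.

Let $P'$ be one of the remaining summands of $G_2$. Apply Proposition~\ref{prop:slice} to the image of $\Sym(P\oplus P')$ in $R$, which is prime. We get a non-zero $\varphi\in F\otimes(P\oplus P')[2]$ whose reduction has finite rank. By the claim, its component in the line $F\otimes P'[2]$ is non-zero. Let $\cF\subset\partial R$ be a submodule such that $\cF_\cO$ is spanned by $\partial G_1$ and the forms $\varphi(*,w)$, for all $P'$. Then $\cF$ has finite rank, and $\cF_\cO$ and $\partial P^+(W)$ span $(\partial R)_\cO$.

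The preimage under $\rho$ of the reductions of $\cF_\cO$ is finite-dimensional. It is stable under the semilinear action of the parity-preserving permutations of the basis of $W$. Since $\partial P^+$ has no part of degree $0$, this preimage is zero. Now use Lemma~\ref{lem:dual}.
\end{proof}

\section{Tame modules}\label{s:tame}

We now formulate the statement to be proved by induction, and reduce it to prime algebras. An object in $\bk$-modules is {\bf finite} if it is a quotient of $\bk\otimes U$ with $U$ of finite length. For an $A$-module $M$, let $T_i(M)=\Tor_i^A(M,\bk)$ be the homology of the Koszul complex $M\otimes\bigwedge^\bullet G$. We call $M$ {\bf tame} if it is finitely generated and, for some $C>0$, each $T_i(M)$ is finite and vanishes in weights $>C(i+1)$.

\begin{theorem}\label{thm:tame}
For $A$ as in \S\ref{ss:slice}, every finitely generated $A$-module is tame.
\end{theorem}

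A module with weights bounded below is finitely generated if and only if $T_0$ is finite. The long exact sequence and the K\"unneth formula give the following.
\begin{enumerate}
\item[(T1)] If two terms of a short exact sequence are tame, so is the third. Tameness passes to summands, and to tensor products with objects of finite length.
\item[(T2)] If $M$ is finitely generated and $M/N$ is tame, then $N$ is finitely generated.
\item[(T3)] If $G=G'\oplus P$, and $M$ is killed by $P$ and tame over $\bk\otimes\Sym(G')$, then $M$ is tame over $A$.
\end{enumerate}

A quotient $R$ of $A$ is {\bf critical} if some finitely generated $R$-module is not tame, but no proper quotient of $R$ has such a module. Here tameness is always taken over $A$. The next argument is modeled on Cohen's theorem about prime ideals.

\begin{proposition}\label{prop:crit}
If Theorem~\ref{thm:tame} fails for $A$, then $A$ has a critical quotient $R$. Moreover:
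\begin{enumerate}
\item[(a)] $R$ is prime, and its finitely generated torsion modules are tame.
\item[(b)] If $N\subset N'$ is an isogeny of $R$-modules and $N'$ is tame, then so is $N$.
\item[(c)] A finitely generated $R$-module that is not tame has a non-zero torsion-free quotient with no non-zero tame submodule.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the ideals $I$ such that some finitely generated $A/I$-module is not tame. If the union of a chain of these were not of this kind, it would be finitely generated by (T2), and so would belong to the chain. Zorn's lemma thus gives a critical quotient.

Suppose $JJ'=0$ for non-zero ideals of $R$. We may take $J$ finitely generated. For each finitely generated $M$, both $JM$ and $M/JM$ are then tame, and so is $M$. This contradiction shows that $R$ is prime, and (a) and (b) follow.

For (c), the same use of (T2) gives a submodule $N\subset M$ maximal such that $M/N$ is not tame. By (T1), $M/N$ has no non-zero tame submodule. It is torsion-free by (a).
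\end{proof}

For a complex $\mathsf{C}$, let $T_b(\mathsf{C})$ be the homology of the total complex $\mathsf{C}\otimes\bigwedge^\bullet G$.

\begin{lemma}\label{lem:complex}
Let $R$ be critical. Let $\mathsf{C}$ be a cochain complex of $R$-modules in cohomological degrees $\ge0$, with weights bounded below, and bounded in each weight. Suppose that $T_b(\mathsf{C})$ is finite for all $b$, zero for $b\ll0$, and zero in weights $>C(|b|+1)$. If $\mathrm{H}^i(\mathsf{C})$ is torsion for $i>0$, then $\mathrm{H}^0(\mathsf{C})$ is tame.
\end{lemma}

\begin{proof}
We use the spectral sequence $T_j(\mathrm{H}^i\mathsf{C})\Rightarrow T_{j-i}(\mathsf{C})$. Say $T_b(\mathsf{C})=0$ for $b<-t$, with $t\ge0$. Suppose $\mathrm{H}^i\mathsf{C}\ne0$ for some $i>t$, and take the least weight in which this happens. In that weight $T_j(\mathrm{H}^{i'}\mathsf{C})=0$ for all $j>0$ and $i'>t$. So $T_0(\mathrm{H}^i\mathsf{C})\neq0$ survives, a contradiction.

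It follows that $T_0(\mathrm{H}^t\mathsf{C})=T_{-t}(\mathsf{C})$, so $\mathrm{H}^t\mathsf{C}$ is finitely generated. If $t>0$ it is torsion, hence tame. The truncation $\tau_{<t}\mathsf{C}$ then satisfies the hypotheses with $t-1$ in place of $t$. We thus reduce to $t=0$, where the result is clear.
\end{proof}

\section{The relatively free case}\label{s:free}

\begin{proposition}\label{prop:free}
Suppose $d\ge1$ and Theorem~\ref{thm:tame} holds for $\bk\otimes\Sym(G_{<d})$. Then no critical quotient of $A$ is relatively free.
\end{proposition}

\begin{proof}
Suppose $R=D\otimes B$ is critical, where $B=\Sym(G_d)$. By Corollary~\ref{cor:sep} and Lemma~\ref{lem:exact}, $\delta$ is exact modulo torsion. We show by induction on $j$ that a finitely generated $M$ with $\delta^{j+1}M$ torsion is tame. This contradicts criticality.

\emph{The case $j=0$.} If this fails, Proposition~\ref{prop:crit}(c) gives a non-zero torsion-free $M$, with $\delta M$ torsion, that has no non-zero tame submodule. Call a module $N$ {\bf closed} if $\Hom(-,N)$ takes isogenies to bijections. Closed modules are torsion-free, and there is an isogeny $M\subset\widehat M$ with $\widehat M$ closed \cite[Ch.~III]{Gab}. Since $\delta$ preserves isogenies, its right adjoint $-\otimes V$ preserves closed modules. So $\partial G_d\otimes\widehat M$ is closed.

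We have $\partial R=(\partial D\otimes B)\oplus(\partial G_d\otimes R)$. Let $\nabla$ be the projection to the second summand. The map $\partial R\otimes_R\widehat M\to\partial\widehat M$ is an isogeny, so $\nabla\otimes1$ extends to an $R$-linear map $\partial\widehat M\to\partial G_d\otimes\widehat M$. Treating a label $s\in S$ as $*$, we obtain
\[
\nabla_s\colon\widehat M[S]\longrightarrow\bigoplus_{s\in T\subset S}G_d[T]\otimes\widehat M[S\setminus T].
\]
By construction, $\nabla_s(rm)$ equals $r\nabla_s(m)$ if $s$ is a label of $m$, and $\nabla_s(r)m$ if $s$ is a label of $r$.

Let $L\subset\widehat M$ be the common kernel of the $\nabla_s$. It is a $D$-submodule, and is non-zero as it contains the part of $\widehat M$ of least degree. We claim that $L\otimes B\to\widehat M$ is injective. This map commutes with the $\nabla_s$, where on $L\otimes B$ the operator $\nabla_s$ extracts the factor $G_d$ containing $s$, if there is one. A kernel element of least degree is thus killed by every $\nabla_s$. It therefore lies in $L$, and is zero.

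Let $L_0\subset L$ be a non-zero finitely generated $D$-submodule. The Koszul homology of $L_0\otimes B$ is that of $L_0$ with respect to $G_{<d}$, so $L_0\otimes B$ is tame. By Proposition~\ref{prop:crit}(b), its intersection with $M$ is a non-zero tame submodule of $M$, a contradiction.

\emph{The case $j>0$.} The module $N=\delta^jM$ is tame by the first case. Hence so is $M^+=(N\otimes V^{\otimes j})^{S_j}$. Iterating $\eta$ gives a map $\theta\colon M\to M^+$. Since $\delta N$ is torsion, $\delta^j(N\otimes V^{\otimes j})$ is the direct sum of $N\otimes\bQ[S_j]$ and a torsion module. This gives an isogeny $\delta^jM^+\to N$, whose composite with $\delta^j\theta$ is the identity. So $\delta^j$ takes the kernel and cokernel of $\theta$ to torsion modules.

By induction the cokernel is tame, and hence so is the image. The kernel is then finitely generated by (T2), and tame by induction. So $M$ is tame.
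\end{proof}

\section{Cohomology on a Grassmannian}\label{s:coh}

We construct an explicit complex that plays the role of cohomology on a Grassmannian of finite-dimensional super quotients of $V$. No geometry is needed in the proofs.

\subsection{The complex}

Let $\cP$ be the category of functors $X$ from pairs of finite sets $T\subset S$ to graded vector spaces as before. A morphism of pairs $(S,T)\to(S',T')$ is a bijection $S\to S'$ carrying $T$ \emph{into} $T'$. The tensor product is defined by splitting $S$. An object $M$ gives $M^c\in\cP$ with $M^c[S,T]=M[S]$. Let $K\subset V^c$ be the part where $T=S$, and put $Q=V^c/K$. These model the tautological bundles.

We can evaluate $X$ on two super vector spaces, using $U$ for $S\setminus T$ and $U'$ for $T$. For instance, $M^c(U,U')=M(U\oplus U')$ and $K(U,U')=U'$.

Define a complex of objects by
\[
\Sigma^i(X)[S]=\bigoplus_{\substack{T_0\subset T\subset S\\ \#(T\setminus T_0)=i}}X[S,T]\otimes\det\bQ^{T\setminus T_0}.
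\]
The differential is $d_1-d_2$, where $d_1$ adds a label $s$ to $T$, and $d_2$ removes a label $s$ from $T_0$. Both wedge with $s$ and sum over $s$. Then $\Sigma$ is an exact symmetric tensor functor. We have $\Sigma(M^c)[S]=M[S]\otimes(\bQ^2\to\bQ)^{\otimes S}$. So the diagonal map $M\to\Sigma^0(M^c)$ is a quasi-isomorphism $M\to\Sigma(M^c)$, compatible with tensor products.

Fix $r\ge1$, and call a partition {\bf large} if it contains the $r\times r$ square. The symmetric group of $S\setminus T_0$ acts on the sum of the terms with given $T_0$. Let $\Sigma'(X)$ be the sum, over $T_0$, of the large isotypic components. By the branching rule it is a subcomplex, and $\Sigma(Y)\otimes\Sigma'(X)\subset\Sigma'(Y\otimes X)$. Put
\[
\Gamma(X)=\Sigma(X)/\Sigma'(X).
\]
This is an exact functor, with associative maps $M\otimes\Gamma(X)\to\Gamma(M^c\otimes X)$. In particular, it takes $R^c$-modules to complexes of $R$-modules. Put $U_0=\bQ^{r-1|r-1}$.

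\begin{proposition}\label{prop:Gamma}
Let $X\in\cP$ and let $M$ be an object.
\begin{enumerate}
\item[(a)] If $X(U_0,-)=0$ then $\Gamma(X)=0$.
\item[(b)] $M\otimes\Gamma(X)\to\Gamma(M^c\otimes X)$ is a quasi-isomorphism.
\item[(c)] $\mathrm{H}^i\Gamma(X)$ vanishes in degree $n$ if $i>r^2+2r\sqrt n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By (S3), $X[S,T]$ contains only large representations of the symmetric group of $S\setminus T$. This persists under induction to $S\setminus T_0$.

(b) Filter both sides by $\#T_0$, counting the labels of $M$ on the left as belonging to $T_0$. This removes $d_2$, leaving complexes of functors of the two sets $T_0$ and $S\setminus T_0$. The complex $(\Sigma(M^c),d_1)$ is the sum of $M$, placed at $T_0=S$, and an acyclic complex. The latter stays acyclic after tensoring with $(\Sigma(X),d_1)$ and discarding large components.

(c) Let $E$ be an even space of dimension $n$. As $\Sigma(K)$ is an isomorphism $V\to V$, the complex $\Sigma(\bigwedge^n(K\otimes E))$ has $i$th term $\bigwedge^{n-i}(V\otimes E)\otimes\Sym^i(V\otimes E)$ and the Koszul differential. Let $I\subset B=\Sym(V\otimes E)$ be the ideal of large partitions. Then
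\[
\mathrm{H}^i\Gamma\big(\textstyle\bigwedge^n(K\otimes E)\big)=\Tor^B_{n-i}(B/I,\bQ)_n.
\]
By \cite[Theorem 3.1]{RW}, if $\Tor^B_j(I,\bQ)_n\ne0$ then $n=(r+q)^2+e$ and $j\ge q^2+2q+e$ for some $q,e\ge0$. Thus $n-j\le r^2+2r\sqrt n$. This proves (c) for $\bigwedge^n(K\otimes E)$, and hence for its summand $K^{\otimes n}$.

By (b), the claim holds for $(V^c)^{\otimes(n-a)}\otimes K^{\otimes a}$. These are the representable functors, so every $X$ of degree $n$ is a quotient of a sum of shifts of them. Since $\Gamma^i(X)=0$ for $i>n$, the claim follows by descending induction on $i$.
\end{proof}

\subsection{Recovering a module}

Let $R$ be prime and let $\cF\subset\partial R$ have finite rank. Take $a_j,u_j$ $(1\le j\le e)$ as in Lemma~\ref{lem:dual}, and take $r>e$. Let $\cF(K)\subset R^c$ be the ideal spanned at $(S,T)$ by the $a(s)$ with $s\in T$ and $a\in\cF[S\setminus s]$. Put $\overline M=M^c/\cF(K)M^c$. Then
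\begin{equation}\label{eq:bar}
\overline M[S\amalg T,T]=(\delta_\cF^{\#T}M)[S].
\end{equation}

Call an $R^c$-module $X$ {\bf torsion} if all the $R$-modules $S\mapsto X[S\amalg T,T]$ are. If $J^c[S,\emptyset]$ kills an element then so does each $J^c[S,T']$, by functoriality. Hence $\Gamma$ takes torsion modules to complexes of torsion modules.

\begin{proposition}\label{prop:recover}
For every $R$-module $M$, the cone $\Phi(M)$ of $M\to\Gamma(\overline M)$ has torsion cohomology.
\end{proposition}

\begin{proof}
Choose a finite-dimensional $U\subset W$ containing the $u_j$, and an even non-nilpotent $h\in R(U)$, such that $a_j\in\cF(U)[1/h]$. The proof of Lemma~\ref{lem:dual} lets us take $h$ and the $a_j$ homogeneous. Put $M^\sharp=M(U\oplus-)[1/h]$. This is an $R$-module, and $M\to M^\sharp$ has torsion kernel by (S2). We first prove the result for $M^\sharp$.

For $s\in S$, define $\pi_s$ on $M^\sharp[S]$ by $\pi_s(m)=\sum_j a_j(s)\,m|_{s=u_j}$. These operators are commuting idempotents. Let $N$ be their common kernel and let $E$ be the $\bQ$-span of the $a_j$. The decomposition into joint eigenspaces reads
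\[
M^\sharp=N\otimes\Sym(E\otimes V).
\]
So $X=(M^\sharp)^c/(E\otimes K)(M^\sharp)^c$ equals $N^c\otimes\Sym(E\otimes Q)$. Since $e<r$, we have $\Gamma(\Sym(E\otimes Q))=\Sym(E\otimes V)$. By Proposition~\ref{prop:Gamma}(b), $M^\sharp\to\Gamma(X)$ is a quasi-isomorphism.

The identity $a=\sum a(u_j)a_j$ shows that $X$ is a quotient of $\overline{M^\sharp}$. Conversely, let $U',h',u'_j,a'_j$ be a copy of our data on new basis vectors. Then $a_i=\sum a_i(u'_j)a'_j$, so a power of $h'$ multiplies each $a_i$ into $R^\sharp\cdot\cF$. By (S2), a non-zero ideal of $R$ does the same. So $\overline{M^\sharp}\to X$ has torsion kernel, and the result holds for $M^\sharp$.

By \eqref{eq:bar} and Lemma~\ref{lem:exact}, the functor $\Phi$ preserves torsion and is exact modulo torsion. So, modulo torsion, $\mathrm{H}^i\Phi(M)\cong\mathrm{H}^{i-1}\Phi(M')$, where $M'=\coker(M\to M^\sharp)$. As $\Phi$ vanishes in cohomological degrees $<-1$, the result follows for all $M$ by induction on $i$.
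\end{proof}

\section{Proofs of the main theorems}\label{s:proof}

\subsection{Proof of Theorem~\ref{thm:tame}}

We use lexicographic induction on $d$ and the length of $G_d$, for all $\bk$ at once. Suppose that $A$ has a critical quotient $R$. If $d=0$, the odd part of $G$ vanishes in $R$, since $R$ is prime. The Hilbert basis theorem and (T3) then show that all finitely generated $R$-modules are tame. So $d\ge1$, and $R$ is not relatively free by Proposition~\ref{prop:free}. By Proposition~\ref{prop:crit}(c), it suffices to show that every finitely generated torsion-free $R$-module $M$ is tame.

\emph{Step 1: the relation.} Take $\cF$ as in Proposition~\ref{prop:slice}, and $a_j,u_j,r$ as in \S\ref{s:coh}. The forms in $F\otimes H$ vanishing on $\cF^\perp$ make up a non-zero graded $F[S_d]$-module. Choose an irreducible submodule. It consists of the forms
\[
p_c=c_1p_1+\cdots+c_mp_m\qquad(p\in P[d]),
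\]
where $P$ is an irreducible object, $P^{\oplus m}\subset G_d$, the $p_a$ are the copies of $p$, and $c_a\in F^\times$. Substituting $w-\sum a_j(w)u_j$ for each argument $w$ of $p_c$ gives zero. Therefore
\begin{equation}\label{eq:pc}
p_c\text{ has image zero in }(\delta_\cF^dR)_\cO.
\end{equation}

\emph{Step 2: the complex.} For non-empty $I\subset[m]$, let $R_I\subset R_F$ be generated over $R$ by the $c_a/c_l$ with $a\in[m]$ and $l\in I$. Put $M_I=R_I\otimes_RM$. Then $M\to M_I$ is an isogeny. Let $X_I$ be the quotient of $\overline{M_I}$ by the action of the elements $p_c/c_l\in R_I^c[S,S]$, where $\#S=d$ and $l\in I$. By \eqref{eq:bar} and \eqref{eq:pc}, the map $\overline{M_I}\to X_I$ has torsion kernel.

The $X_I$ are the sections of a quasi-coherent sheaf $X$ over the standard affine opens of $\mathbf{P}=\mathbf{P}^{m-1}_\bk$. It is coherent in each weight. Let $\mathsf{C}$ be the total complex of the \v{C}ech complex of $\Gamma(X)$. By Proposition~\ref{prop:recover}, the cone of each map $M\to\Gamma(X_I)$ has torsion cohomology. The same therefore holds for $M\to\mathsf{C}$. Thus $\mathrm{H}^i(\mathsf{C})$ is torsion for $i>0$, and $M\to\mathrm{H}^0(\mathsf{C})$ is an injective isogeny. By Proposition~\ref{prop:crit}(b), it remains to check the hypotheses of Lemma~\ref{lem:complex}.

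\emph{Step 3: the inductive bound.} Let $\cH_q$ be the $q$th homology sheaf of $X\otimes(\bigwedge^\bullet G)^c$. Consider the $l$th chart, with coordinate ring $\bk'=\bk[t_a:a\ne l]$, and put $t_l=1$. Then $X_{\{l\}}(U_0,-)$ is a finitely generated module over
\[
\bk'\otimes\Sym\big(G(U_0\oplus-)\big),
\]
with Koszul homology $\cH_q(U_0,-)$. The object $G(U_0\oplus-)$ has finite length and weight $1$, and its part of degree $d$ is $G_d$. The copy of $P$ given by $p\mapsto\sum t_ap_a$ acts by zero. After a $\bk'$-linear change of generators, it is a summand of $G_d$. So the inductive hypothesis and (T3) apply. We obtain $C>0$ such that $\cH_q(U_0,-)$ vanishes in weights $>C(q+1)$, on all $m$ charts. By Proposition~\ref{prop:Gamma}(a), so does $\Gamma(\cH_q)$.

\emph{Step 4: the estimate.} The weights of $X\otimes(\bigwedge^\bullet G)^c$ are bounded below. In weight $w$ this complex is bounded and lies in degrees $\le3w+n_0$, for a constant $n_0$. So all our complexes are bounded in each weight. By Proposition~\ref{prop:Gamma}(b), $T_b(\mathsf{C})$ is, weight by weight, filtered by subquotients of
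\[
\mathrm{H}^j\big(\mathbf{P},\mathrm{H}^i\Gamma(\cH_q)\big),\qquad q=b+i+j,\quad 0\le j<m.
\]
These are finite in each weight, by Serre's finiteness theorem. If one is non-zero in weight $w$, then Step~3 and Proposition~\ref{prop:Gamma}(c) give
\[
w\le C(q+1)\le C\big(b+m+r^2+2r\sqrt{3w+n_0}\big).
\]
Hence $w\le2Cb+C'$ for a constant $C'$. As $w$ is bounded below, $T_b(\mathsf{C})$ is finite, vanishes for $b\ll0$, and obeys a linear bound. This completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:tca}}

The algebra is a quotient of some $A$ with weights forgotten. So it suffices to treat a submodule $N\subset A\otimes U$, not necessarily graded by weight, where $U$ has finite length and weight $0$. The top weight components of elements of $N$ span a graded submodule. It is finitely generated by Theorem~\ref{thm:tame} and (T2). Lifts of its generators generate $N$, by induction on the top weight. \qed

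\subsection{Proof of Theorem~\ref{thm:cat}}

We run the initial term argument of \cite[\S 4]{SS} with coefficients in $\FI[\cB]$-modules. Noetherianity descends along essentially surjective functors with property~(F) \cite[\S 3.2]{SS}, so assume $\cC=\cG\times\FI[\cB]$. A principal projective has the form $y\mapsto\bigoplus_{f\colon x\to y}N$, where $N$ is a principal projective of $\FI[\cB]$. By Theorem~\ref{thm:tca}, $N$ is noetherian.

Fix an ordering $\preceq$ on $\Hom_\cG(x,-)$. For a subrepresentation $M$, let $I_M(f)\subset N$ consist of the $f$-components of the elements of $M$ supported on morphisms $\preceq f$. Then $I_M$ is an order-preserving map from the noetherian poset of morphisms out of $x$ to the poset of submodules of $N$. Such maps satisfy the ascending chain condition \cite[\S 2]{SS}. Finally, if $M\subset M'$ and $I_M=I_{M'}$, then $M=M'$ by induction along $\preceq$. \qed

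\section{A counterexample in positive characteristic}\label{s:p}

We now prove Theorem~\ref{thm:p}. Since $\bk/p\bk$ is a non-zero $\mathbf{F}_p$-algebra, it is enough to work over $\mathbf{F}_p$ and extend scalars.

Let $B[S]$ have as a basis the words $S\to\{x,y,u\}$. Then $B$ is a tca, graded by the number of occurrences of each letter. In the products below, the factors have disjoint labels. Put $e=d-2q$. Let $M\subset B$ be spanned by the words in which $x,y,u$ occur $mq,mq,me$ times, for some $m\ge0$. Let $g$ be the sum of all words with $q-1$ letters $x$ and $q$ letters $y$, and put
\[
f=g\,x\,u^e\in M[d],\qquad \omega=xy-yx.
\]
We make $M$ a representation of $\FI[\mathcal{L}_d]$ by inserting $f$ on each ordered block.

\begin{lemma}
The representation $M$ is finitely generated.
\end{lemma}

\begin{proof}
Suppose $b=x_sb_1+y_sb_2$, where $s$ is a label, and let $b'$ be $b$ with $s$ replaced by a new label $t$. Then
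\[
y_tb-y_sb'=(x_sy_t-y_sx_t)b_1,\qquad x_sb'-x_tb=(x_sy_t-y_sx_t)b_2.
\]
So $\omega b_1$ and $\omega b_2$ lie in the ideal $(b)$ of $B$. Removing the labels of $g$ one at a time gives $\omega^{2q-1}\in(g)$.

Modulo $(\omega)$ we have $g=\binom{2q-1}{q}x^{q-1}y^q$, and the coefficient is $1$ in $\mathbf{F}_p$. Hence $(x^{q-1}y^q)^{2q-1}\in(g)$. It follows that every word of $M$ with $m>2q$ lies in $(f)$. By the grading, such a word is a sum of products of $f$ with elements of $M$. So $M$ is generated in degrees $\le2qd$.
\end{proof}

Let $D_j(b)$ be the coefficient of $t^j$ after substituting $y+tx$ for $y$ in $b$. Put
\[
Z=\{b\in M: D_jb=0\text{ for }0<j<q\}.
\]

\begin{lemma}
$Z$ is a subrepresentation of $M$ that is not finitely generated.
\end{lemma}

\begin{proof}
We have $f=D_{q-1}\theta$, where $\theta=y^{2q-1}xu^e$. For $0<j<q$ we have $D_jD_{q-1}=\binom{q-1+j}{j}D_{q-1+j}=0$, by Lucas's theorem. So $f\in Z$. By the Leibniz rule, $Z$ is closed under products and $fb=D_{q-1}(\theta b)$ for $b\in Z$. Thus $Z$ is a subrepresentation. If it were finitely generated, it would lie in the image of $D_{q-1}$ in all large degrees.

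The substitution fixes $\omega$ and $u$, so $z=\omega^{mq}u^{me}$ lies in $Z$ for each $m\ge1$. It also fixes two functionals: the coefficient of $u$ on $B[1]$, and the coefficient of $xy$ minus that of $yx$ on $B[2]$. Apply the first to each of the last $me$ labels. Apply the second to the pairs $(2,3),(4,5),\dots,(2mq-2,2mq-1)$. The resulting map $B[md]\to B[2]$ commutes with $D_{q-1}$ and sends $z$ to $\pm\omega$. Since $q-1\ge2$, the image of $D_{q-1}$ on $B[2]$ lies in the span of $xx$. So $z$ is not in the image of $D_{q-1}$.
\end{proof}

Theorem~\ref{thm:p} follows from the two lemmas.

\section{Open problems}

\subsection{Higher degree}
Does Theorem~\ref{thm:tca} hold in all degrees? Proposition~\ref{prop:slice} fails in degree four, because the square of a quadric of infinite rank vanishes on no subspace of finite codimension. One would need a substitute for \S\ref{s:coh} on Grassmannians of forms of higher degree.

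\subsection{Small blocks in positive characteristic}
What is the least degree in which noetherianity fails in characteristic $p$? Theorem~\ref{thm:p} bounds it by $2p$ for odd $p$, and by $8$ for $p=2$. Whether the category of matchings is noetherian over all noetherian rings, as expected in \cite[\S 11.4]{SS}, is not decided here.

\end{document}
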